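\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}

\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Bij}{Bij}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cut}{cut}
\newcommand{\CO}{\mathcal O}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CS}{\mathcal S}
\newcommand{\CT}{\mathcal T}
\newcommand{\NC}{\mathsf{NC}}

\title{Isomorphism for Graphs Excluding a Minor\\in Polylogarithmic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

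\begin{document}
\maketitle

\begin{abstract}
We study the space complexity and the parallel complexity of isomorphism testing for graphs that exclude a fixed minor.
We prove that, on every proper minor-closed class, isomorphism can be decided in space $\CO((\log n)^c)$, and in parallel time $\CO((\log n)^c)$ with $n^{\CO(\log n)}$ processors, where $c$ is an absolute constant.
Polylogarithmic bounds were previously known for particular classes, such as graphs of bounded genus (Elberfeld and Kawarabayashi, STOC 2014) and of bounded tree-width (Elberfeld and Schweitzer, 2017).

The main ingredient is a separator theorem.
After individualizing a bounded number of vertices of a minor-free graph, one can compute in $\NC$ an isomorphism-invariant balanced separator that is partitioned into color classes of bounded size.
\end{abstract}

\section{Introduction}

The Graph Isomorphism Problem can be solved in quasipolynomial time \cite{Babai16}, the best current bound being $n^{\CO(\log n)}$ \cite{HJ26}.
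Much less is known about the space and the parallel time it requires.
Such bounds have been established one graph class at a time, mostly for classes closed under minors.
Miller and Reif \cite{MR91} placed planar graph isomorphism in $\NC$, and Grohe and Verbitsky \cite{GV06} did the same for graphs of bounded tree-width.
Logarithmic space was later shown to suffice for planar graphs \cite{DLNTW09}, for graphs excluding $K_5$ or $K_{3,3}$ as a minor \cite{DNTW09}, for graphs of bounded genus \cite{EK14}, and for graphs of bounded tree-width \cite{ES17}.

All these classes exclude some complete graph $K_h$ as a minor.
Under this assumption alone, Ponomarenko \cite{Pon91} gave a polynomial-time isomorphism test more than thirty years ago, and several others have followed \cite{Grohe17,GNW20,LPPS22}.
But these algorithms proceed sequentially.
They rely on Luks's recursion for groups with restricted composition factors, on an unbounded number of refinement rounds, or on the explicit construction of structural decompositions.
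To the best of our knowledge, no algorithm using space or parallel time $n^{o(1)}$ was known for an arbitrary excluded minor.
This leaves the question whether the polylogarithmic bounds above extend to every proper minor-closed class.

\paragraph{Results.}
We show that they do.

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ such that the following holds for every fixed $h$.
Given two vertex-colored $n$-vertex graphs that exclude $K_h$ as a minor, one can decide whether they are isomorphic, and find an isomorphism if there is one,
\begin{enumerate}
\item by uniform circuits of depth $\CO((\log n)^c)$ and size $n^{\CO(\log n)}$, and
\item deterministically in space $\CO((\log n)^c)$.
\end{enumerate}
The hidden constants depend on $h$.
\end{theorem}

The circuits have quasipolynomial size.
So the theorem does not place the problem in $\NC$ or in logarithmic space, and these two stronger statements remain open.

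Our starting point is an idea from Neuen's work on hypergraph isomorphism \cite{Neuen20}.
Suppose three disjoint connected sets are each adjacent to all vertices of a color class.
If $K_{3,h}$ is excluded as a minor, then the class has fewer than $h$ vertices \cite[Lemma 6.2]{Neuen20}.
Small classes need not be individualized by brute force, since a permutation group can keep track of all their orderings at once.
Neuen finds small classes by Color Refinement, splits them, and repeats.
There are three obstacles to doing this in parallel.
Color Refinement is $\mathsf P$-complete \cite{Grohe99}, the number of repetitions may be linear, and the required group computations are not known to be in $\NC$.

We avoid all three by finding many small classes at the same time, enough to form a balanced separator.
Fix vertices $s$ and $z$, let $D$ be the union of all shortest paths between them, and let $C$ be a component of $G-D$.
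Consider the vertices of $D$ that are adjacent to $C$ and have distance $j$ from $s$.
Each of them is adjacent to three disjoint connected sets: the earlier part of $D$, the later part of $D$, and $C$.
So we expect this set to be small, simultaneously for all $j$, and no refinement is needed to compute it.

It is known that minor-free graphs have balanced separators consisting of few shortest paths \cite{AG06}.
However, we cannot simply apply the observation to such paths.
First, a $K_h$-minor-free graph may well contain large $K_{3,m}$-minors.
We choose the paths so that \emph{all} shortest paths with the same endpoints avoid the vortices of the Graph Minor Structure Theorem.
The remaining $K_{3,m}$-minors are then hidden behind small separators, which we select invariantly.
Second, $D$ may be much larger than a single path, and $G-D$ may have no large component $C$ at all.
Here we use that any two connected sets with this defect must intersect.
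We take a minimal such set $D$ and let the other paths stop when they reach it.

The outcome is the separator theorem stated as Theorem~\ref{thm:separator} below.
The structure theorem appears only in its proof; the algorithm computes nothing but distances and connected components.
Given the separators, isomorphism is tested by divide and conquer.
All permutation groups that arise have orbits of bounded size, and for these the necessary operations are available in $\NC$.

\paragraph{Applications.}
Individualizing one vertex in each of two copies of a graph gives the following consequence.

\begin{corollary}
For every proper minor-closed class, the orbits of the automorphism group of a graph from the class can be computed within the bounds of Theorem~\ref{thm:main}.
\end{corollary}

It also follows that isomorphism on such a class is not $\mathsf P$-hard under logspace reductions, unless every problem in $\mathsf P$ can be solved in polylogarithmic space.

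\paragraph{Related Work.}
Separators built from shortest paths go back to Lipton and Tarjan \cite{LT79}.
They were extended to surfaces by Eppstein \cite{Eppstein00} and to minor-free graphs by Abraham and Gavoille \cite{AG06}.
Our way of cutting through vortices follows Dujmovi\'c, Morin and Wood \cite{DMW17}.
These separators are not isomorphism-invariant.
Unions of shortest paths serve as invariant substitutes for single paths in the work of Grohe \cite{Grohe17} and of Grohe and Kiefer \cite{GK19} on the Weisfeiler--Leman dimension.
For planar graphs, the Weisfeiler--Leman algorithm is known to need only logarithmically many rounds \cite{GK21}.
Neuen's argument on small color classes was extended to arbitrary excluded minors, in the sequential setting, by Grohe, Neuen and Wiebking \cite{GNW20}.
Parallel isomorphism testing with bounded color classes is due to Luks \cite{Luks86}.

\paragraph{Structure of the Paper.}
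Section~\ref{sec:prelim} collects the tools we use.
The separator theorem is proved in Section~\ref{sec:separators}, and Theorem~\ref{thm:main} is derived from it in Section~\ref{sec:algorithm}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Graphs}

Graphs are finite and simple.
A vertex set is \emph{connected} if it induces a connected subgraph, and components are identified with their vertex sets.
We write $N(K)$ for the set of vertices outside $K$ that have a neighbor in $K$.

\paragraph{Balanced Separators.}
Let $G$ have $n$ vertices and let $Z\subseteq V(G)$.
We denote by $H(Z)$ the component of $G-Z$ with more than $n/2$ vertices, and put $H(Z)=\emptyset$ if there is none.
In the latter case $Z$ is a \emph{balanced separator}.
Note that $Z\subseteq Z'$ implies $H(Z')\subseteq H(Z)$.
We use the standard fact that every tree decomposition has a bag which is a balanced separator.

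\paragraph{Intervals.}
For vertices $s,z$ of a connected graph, the \emph{interval} between them is
\[D(s,z)\coloneqq\{v\mid \dist(s,v)+\dist(v,z)=\dist(s,z)\}.\]
Its \emph{$j$-th layer} consists of its vertices at distance $j$ from $s$.
Intervals are connected, and $D(s,v)\subseteq D(s,z)$ for $v\in D(s,z)$.
If $0<j<\dist(s,z)$, then the layers before $j$ form a connected set, and so do the layers after $j$.
Every vertex of layer $j$ has a neighbor in both sets.

\paragraph{Surfaces.}
We refer to \cite{MT01} for background.
Adding an edge increases the Euler genus by at most $2$.
By Euler's formula, a graph of Euler genus at most $g$ has no $K_{3,m}$-minor with $m>2g+2$.
The next lemma is known \cite{Eppstein00,DMW17}.
We include the proof because it is usually stated for breadth-first search trees only.

\begin{lemma}\label{lem:cotree}
Let $J$ be a connected graph of Euler genus at most $g$, and let $T$ be a spanning tree with root $r$.
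Then $J$ has a tree decomposition in which every bag is the union of at most $2g+3$ paths of $T$ ending in $r$.
\end{lemma}

\begin{proof}
Take a cellular embedding of Euler genus at most $g$.
Add edges, possibly loops or parallel edges, until every face is incident with at most three vertices.
The duals of the edges outside $T$ form a connected spanning subgraph of the dual graph; let $T^*$ be a spanning tree of it.
By Euler's formula, the set $E_0$ of edges used by neither $T$ nor $T^*$ has size at most $g$.
We use $T^*$ as the decomposition tree.
The bag of a face consists of the $T$-paths to $r$ from the vertices of the face and from the ends of the edges in $E_0$.

Every edge is contained in a bag.
Let $v$ be a vertex and let $T_v$ be the subtree below $v$.
If $v=r$ or $T_v$ contains an end of an edge in $E_0$, then $v$ lies in all bags.
Otherwise $v$ lies exactly in the bags of the faces incident with $T_v$.
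Walk once around $T_v$, starting and ending at the edge from $v$ to its parent.
This walk visits all these faces, and it only crosses edges whose duals are in $T^*$.
So the faces form a subtree of $T^*$.
\end{proof}

\subsection{Group Theory}

Maps are composed from left to right, and groups are given by generators.

\begin{theorem}[Babai, Luks, Seress \cite{BLS87}]\label{thm:bls}
For permutation groups, testing membership and computing generators for the pointwise stabilizer of a given set are in $\NC$.
\end{theorem}

Two standard consequences are needed.
First, a generating list of a group of degree $n$ can be shortened to length $\CO(n\log n)$ in $\NC$, by discarding each generator that lies in the group generated by its predecessors.
Second, given $\Gamma\le\Sym(\Omega)$ and points $x_1,y_1,\dots,x_m,y_m$, one can find in $\NC$ an element of $\Gamma$ that maps each $x_i$ to $y_i$, if there is one.
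For this, let $\Gamma\wr S_2$ act on $\Omega\times\Omega$ and compute the pointwise stabilizer of the pairs $(x_i,y_i)$.
A generator that exchanges the two coordinates exists if and only if the desired element does, and it yields such an element.

A \emph{$k$-sequence} is a sequence $\CB=(B_1,\dots,B_m)$ of pairwise disjoint nonempty sets of size at most $k$, called its \emph{classes}.
Two $k$-sequences $\CB$ and $\CB'$ are \emph{compatible} if they have the same length and $|B_i|=|B_i'|$ for all $i$.
In this case $\Bij(\CB,\CB')$ denotes the set of bijections $\bigcup_i B_i\to\bigcup_i B_i'$ that map each $B_i$ to $B_i'$.
By a \emph{coset} we mean the empty set, or a set $\Gamma\varphi$ with $\Gamma\le\prod_i\Sym(B_i)$ and $\varphi\in\Bij(\CB,\CB')$.
It is represented by $\varphi$ and generators for $\Gamma$.

\begin{lemma}\label{lem:cosets}
Let $k$ be fixed.
Given a list of cosets in $\Bij(\CB,\CB')$, one can compute in $\NC$ their intersection, and also their union provided that it is a coset.
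\end{lemma}

\begin{proof}
Identify each $B_i'$ with $B_i$, and consider two cosets $\Gamma\varphi$ and $\Delta\psi$.
The group $\Gamma\times\Delta$ acts on the disjoint union of the sets $\Sym(B_i)$ by $x\mapsto\gamma^{-1}x\delta$, and on $\bigcup_iB_i$ through its first factor.
The degree of this action is linear in $m$.
We have $\gamma\varphi=\delta\psi$ if and only if, for every $i$, the pair $(\gamma,\delta)$ maps the identity of $\Sym(B_i)$ to the restriction of $\varphi\psi^{-1}$ to $B_i$.
So we can find an element of the intersection, and the pointwise stabilizer of the identities gives $\Gamma\cap\Delta$.
Longer lists are intersected along a balanced binary tree, shortening the generating lists at each step.

If a union of nonempty cosets $\Gamma_j\varphi_j$ is a coset, then it equals $\Gamma\varphi_1$, where $\Gamma$ is generated by the groups $\Gamma_j$ and the elements $\varphi_j\varphi_1^{-1}$.
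\end{proof}

\subsection{Near-Embeddings}

A \emph{separation} of $G$ is a pair $(Y,Y')$ with $Y\cup Y'=V(G)$ and no edge between $Y\setminus Y'$ and $Y'\setminus Y$.
Its \emph{order} is $|Y\cap Y'|$.
A \emph{tangle of order $\theta$} is a set $\CT$ of separations of order less than $\theta$ with two properties.
It contains $(Y,Y')$ or $(Y',Y)$ for every such separation, and $G[Y_1]\cup G[Y_2]\cup G[Y_3]\neq G$ for any three members $(Y_i,Y_i')$ of $\CT$.

\begin{definition}
Let $\alpha\ge3$.
An \emph{$\alpha$-near-embedding} of $G$ consists of a set $A$ of at most $\alpha$ vertices, a surface $\Sigma$ of Euler genus at most $\alpha$, and edge-disjoint subgraphs $G_0,G_1,\dots,G_q$ whose union is $G-A$.
For $i\geq1$, the graph $G_i$ is called a \emph{vortex}, the set $\Omega_i\coloneqq V(G_i)\cap V(G_0)$ is its \emph{society}, and its other vertices are \emph{inner} vertices.
We require the following.
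\begin{enumerate}
\item Distinct vortices only share vertices of $G_0$.
\item There are closed discs $\Delta_1,\dots,\Delta_q\subseteq\Sigma$ with disjoint interiors, and an embedding of $G_0$ in $\Sigma$ that avoids these interiors and meets the boundary of $\Delta_i$ exactly in $\Omega_i$.
\item Each vortex is either \emph{small} or \emph{large}. A small vortex has at most three society vertices.
\item There are at most $\alpha$ large vortices, and they are pairwise disjoint.
Each has a path decomposition $(P_1,\dots,P_m)$ with $w_j\in P_j$ and $|P_j\cap P_{j+1}|\le\alpha$, where $w_1,\dots,w_m$ are its society vertices in their order around the disc.
\end{enumerate}
\end{definition}

A \emph{piece} is the vertex set of a small vortex or a bag $P_j$ of a large vortex.
The \emph{boundary} $\partial P$ of a piece $P$ is the society in the first case.
In the second case it is
\[\partial P_j\coloneqq\{w_j\}\cup(P_j\cap P_{j-1})\cup(P_j\cap P_{j+1}),\]
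where $P_0=P_{m+1}=\emptyset$.
Thus $|\partial P|\le2\alpha+1$, and in $G-A$ all neighbors of $P\setminus\partial P$ lie in $P$.

We use the structure theorem of Robertson and Seymour \cite[(3.1)]{RS03} in the formulation of \cite{DKMW12}.

\begin{theorem}[\cite{RS03,DKMW12}]\label{thm:structure}
For every $h$ there are $\alpha$ and $\theta_0$ with the following property.
If $G$ excludes $K_h$ as a minor and $\CT$ is a tangle of $G$ of order at least $\theta_0$, then $G$ has an $\alpha$-near-embedding such that, for every $(Y,Y')\in\CT$ with $A\subseteq Y\cap Y'$, the set $Y'\setminus A$ is not contained in a piece.
\end{theorem}

For the rest of the paper we fix $h$, the corresponding $\alpha$ and $\theta_0$, and the constants
\begin{gather*}
\theta\coloneqq\max\{\theta_0,3\alpha+2\},\qquad b\coloneqq7\alpha+6,\qquad g\coloneqq3\alpha+6,\\
k_0\coloneqq\max\{3\theta,2b\},\qquad k\coloneqq\max\{k_0,(2g+3)(2\alpha+6)\}.
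\end{gather*}
A graph is \emph{robust} if it has no balanced separator of size at most $k_0$.

\begin{lemma}\label{lem:light}
Every robust graph that excludes $K_h$ as a minor has an $\alpha$-near-embedding such that $H(A\cup\partial P)\cap P=\emptyset$ for every piece $P$.
\end{lemma}

\begin{proof}
Let $\CT$ consist of the separations $(Y,Y')$ of order less than $\theta$ with $H(Y\cap Y')\subseteq Y'$.
Given three members, the union $Z$ of their separators has size at most $3\theta$.
So $H(Z)\ne\emptyset$, and this set avoids all three first sides.
Hence $\CT$ is a tangle, and we apply Theorem~\ref{thm:structure}.

For a piece $P$, the pair $(V(G)\setminus(P\setminus\partial P),\,P\cup A)$ is a separation with separator $A\cup\partial P$.
Its order is less than $\theta$, and it is not in $\CT$.
So $H(A\cup\partial P)$ lies on the first side and avoids $P$.
\end{proof}

\section{Separators with Small Color Classes}\label{sec:separators}

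A \emph{seed} of a nonempty graph $G$ is a pair $\sigma=(A,\bar p)$, where $A$ is a set of at most $\alpha$ vertices and $\bar p\in V(G)^k$.
This section proves the following theorem.

\begin{theorem}\label{thm:separator}
There is an $\NC$-computable function that assigns to every graph $G$ and every seed $\sigma$ of $G$ a $k$-sequence $\CS(G,\sigma)$ of subsets of $V(G)$ such that
\begin{enumerate}[label=(\roman*)]
\item\label{item:invariant} every isomorphism $\varphi\colon G\to G'$ maps $\CS(G,\sigma)$ to $\CS(G',\sigma^\varphi)$, class by class, and
\item\label{item:balanced} if $G$ excludes $K_h$ as a minor, then for some seed $\sigma$ the union of the classes of $\CS(G,\sigma)$ is a balanced separator of $G$.
\end{enumerate}
\end{theorem}

\subsection{Shields}

The sets that we obtain from layers of intervals need not be small, but they can be cut off from most of the graph by few vertices.
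We first explain how to choose these vertices invariantly.

A set $Z$ is a \emph{shield} for $U\subseteq V(G)$ if $H(Z)\cap U=\emptyset$.
The sets $Z$ and $U$ may intersect.

\begin{lemma}\label{lem:shield}
Let $G$ be robust and suppose that $U$ has a shield of size at most $b$.
Among the shields for $U$ of minimum size, there is a unique one for which $H(Z)$ is inclusion-maximal.
\end{lemma}

\begin{proof}
Let $\mu\le b$ be the minimum size.
Let $Z_1,Z_2$ be shields of size $\mu$, and put $H_i\coloneqq H(Z_i)$.
The set $N(H_i)\subseteq Z_i$ is also a shield, so $Z_i=N(H_i)$.
In particular, $Z_i$ is determined by $H_i$.

The sets $H_1$ and $H_2$ intersect, so their union is connected.
Hence $N(H_1\cup H_2)$ is a shield, with large component $H_1\cup H_2$.

Next, $N(H_1\cap H_2)\subseteq Z_1\cup Z_2$.
Thus $H(N(H_1\cap H_2))$ contains $H(Z_1\cup Z_2)$, which is a nonempty subset of $H_1\cap H_2$ because $G$ is robust.
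Being connected, $H(N(H_1\cap H_2))$ is contained in $H_1\cap H_2$.
So $N(H_1\cap H_2)$ is a shield as well.

By submodularity,
\[|N(H_1\cup H_2)|+|N(H_1\cap H_2)|\le|N(H_1)|+|N(H_2)|=2\mu.\]
Therefore $N(H_1\cup H_2)$ is a shield of minimum size.
The sets $H(Z)$ of minimum shields are thus closed under unions, and the lemma follows.
\end{proof}

We denote this shield by $\cut(U)$.
If $U$ has no shield of size at most $b$, we put $\cut(U)\coloneqq\emptyset$.

\subsection{The Construction}

Let $\sigma=(A,p_1,\dots,p_k)$ be a seed of $G$.
If $G$ is not robust, then $\CS(G,\sigma)$ has the single class $\{p_1,\dots,p_k\}$.

Suppose that $G$ is robust and let $F\coloneqq G[H(A)]$.
Distances and intervals are taken in $F$ from now on, and $|F|$ denotes its number of vertices.
A pair $(s,z)$ of vertices of $F$ is \emph{spacious} if $F-D(s,z)$ has a component with at least $|F|/2$ vertices.
This component is unique because $D(s,z)\ne\emptyset$, and we call it $C(s,z)$.
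For a spacious pair we define
\[U_j(s,z)\coloneqq\{u\in D(s,z)\mid \dist(s,u)=j\text{ and }u\in N(C(s,z))\}.\]
Now form the list that starts with $A$ and $\{p_1,\dots,p_k\}$ and continues with the sets
\[\cut\bigl(U_j(p_i,p_{i'})\bigr),\qquad (p_i,p_{i'})\text{ spacious},\quad 0\le j\le\dist(p_i,p_{i'}),\]
in lexicographic order of $(i,i',j)$.
Remove from each set the vertices that occur in earlier sets, and then delete the empty sets.
The result is $\CS(G,\sigma)$.

This is a $k$-sequence, and it satisfies \ref{item:invariant} since no choices were made.
Distances and components can be computed in $\NC$, and there are only polynomially many vertex sets of size at most $k_0$ to try.
So the function is in $\NC$.

If $G$ is not robust, then \ref{item:balanced} holds: we let $\bar p$ contain a balanced separator of size at most $k_0$.
\emph{For the remainder of this section, $G$ is robust and excludes $K_h$ as a minor.}
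We fix a near-embedding as in Lemma~\ref{lem:light}, and use its set $A$ as the first entry of the seed.
It remains to choose $\bar p$.

\subsection{Intervals that Avoid the Large Vortices}

Let $W_0$ be the set of all vertices of large vortices, including their societies.
A pair $(s,z)$ of vertices of $F$ is \emph{flat} if $D(s,z)\cap W_0=\emptyset$.
It is \emph{good} if it is flat and spacious.

Let $\widehat G$ be obtained from $G_0$ as follows.
For every vortex, join cyclically consecutive society vertices, and add a new vertex, the \emph{hub} of the vortex, adjacent to the whole society.
All of this can be drawn inside the discs, so $\widehat G$ has Euler genus at most $\alpha$.
The society of every small vortex is a clique of $\widehat G$.

The next lemma is our version of the $K_{3,h}$-argument from \cite{Neuen20}.

\begin{lemma}\label{lem:thin}
If $(s,z)$ is good, then every set $U_j(s,z)$ has a shield of size at most $b$.
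\end{lemma}

\begin{proof}
Write $U\coloneqq U_j(s,z)$ and $C\coloneqq C(s,z)$.
If $|U|\le1$, then $U$ itself is a shield.
So assume $|U|\ge2$, which implies $0<j<\dist(s,z)$.
Let $L$ and $R$ be the unions of the layers of $D(s,z)$ before and after $j$.
The sets $L,R,C,U$ are pairwise disjoint, the first three are connected, and every vertex of $U$ has a neighbor in each of them.
Moreover, $L$, $R$ and $U$ avoid $W_0$.

Suppose first that one of $L,R,C$ contains no vertex of $G_0$.
Then it consists of inner vertices of a single vortex, and $U$ is contained in that vortex.
The vortex is small because $U$ avoids $W_0$.
By Lemma~\ref{lem:light}, its society together with $A$ is a shield for $U$.

So let all three sets meet $V(G_0)$.
Put $\widehat L\coloneqq L\cap V(G_0)$ and $\widehat R\coloneqq R\cap V(G_0)$.
Let $\widehat C$ consist of $C\cap V(G_0)$ and the hubs of those large vortices whose society meets $C$.
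These three sets are disjoint.
They are also connected in $\widehat G$: a subpath through a small vortex can be replaced by an edge of its society, and a subpath of $C$ through a large vortex by a path via the hub.

Let $M$ consist of the vertices in $U\cap V(G_0)$ and the hubs of those small vortices that have an inner vertex in $U$.
Then $M$ is disjoint from $\widehat L\cup\widehat R\cup\widehat C$.

\begin{claim}
In $\widehat G$, every vertex of $M$ has a neighbor in each of $\widehat L$, $\widehat R$ and $\widehat C$.
\end{claim}

\begin{proof}
Let $u\in U$ and $Y\in\{L,R,C\}$, and choose an edge $uy$ with $y\in Y$.
Since $u\notin W_0$, this edge belongs to $G_0$ or to a small vortex.
In the first case $u\in M$ and $y\in\widehat Y$ are adjacent in $\widehat G$.

In the second case, $Y$ meets the vortex, is connected, and contains a vertex of $G_0$.
So it contains a society vertex $w$ of this vortex.
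If $u\in V(G_0)$, then $u$ is in the same society and hence adjacent to $w$ in $\widehat G$.
Otherwise $u$ is an inner vertex of this vortex, and the corresponding hub is adjacent to $w$.
\end{proof}

Thus $\widehat G$ has a $K_{3,|M|}$-minor, and $|M|\le2\alpha+2$.
Let $Z$ consist of $A$, the set $U\cap V(G_0)$, and the societies of the small vortices whose hubs are in $M$.
Then $|Z|\le\alpha+3(2\alpha+2)=b$.
Every vertex of $U$ lies in $Z$, or in a piece $P$ with $A\cup\partial P\subseteq Z$.
By Lemma~\ref{lem:light}, $Z$ is a shield for $U$.
\end{proof}

\subsection{A Forest of Good Paths}

We now build a rooted spanning forest of $F$ whose paths to the roots are covered by good intervals.
Paths that stop when they first reach $W_0$ give flat intervals.
To make the intervals spacious, we add one more set at which the paths stop.

If some flat pair is not spacious, choose such a pair $(s_0,z_0)$ with $\dist(s_0,z_0)$ minimum, and put $D_0\coloneqq D(s_0,z_0)$.
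Otherwise let $D_0\coloneqq\{s_0\}$ for an arbitrary vertex $s_0\in V(F)\setminus W_0$, or $D_0\coloneqq\emptyset$ if there is no such vertex.
In every case $D_0$ avoids $W_0$.

\begin{lemma}\label{lem:bramble}
Every flat pair $(s,z)$ with $D(s,z)\cap D_0=\emptyset$ is good.
\end{lemma}

\begin{proof}
We may assume that $D_0$ is the interval of a pair that is not spacious, since otherwise all flat pairs are good.
The connected set $D(s,z)$ lies in a component $K$ of $F-D_0$, and $|K|<|F|/2$.
The set $V(F)\setminus K$ is connected, because $D_0$ is connected and every component of $F-D_0$ has a neighbor in $D_0$.
This set avoids $D(s,z)$ and has more than $|F|/2$ vertices.
\end{proof}

Let $W\coloneqq(W_0\cap V(F))\cup D_0$, which is nonempty.
We define a parent function on $F$.
\begin{itemize}
\item The parent of a vertex outside $W$ is a neighbor that is one step closer to $W$.
\item The parent of a vertex in $D_0\setminus\{s_0\}$ is a neighbor in $D_0$ that is one step closer to $s_0$.
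\item The vertex $s_0$ and the vertices in $W_0$ have no parent.
\end{itemize}
Let $Q(v)$ be the path that starts in $v$ and follows parents as long as possible.
It ends in $s_0$ or in $W_0$, and only its last vertex can belong to $W_0$.

\begin{lemma}\label{lem:paths}
For every $v\in V(F)$, the path $Q(v)$ is covered by one vertex and the intervals of at most two good pairs.
\end{lemma}

\begin{proof}
Let $v=v_0,v_1,\dots,v_\ell$ be the initial segment of $Q(v)$ up to its first vertex in $W$, so that $\ell=\dist(v,W)$.
We take $v_\ell$ as the single vertex.

If $\ell\ge1$, then $D(v,v_{\ell-1})$ contains $v_0,\dots,v_{\ell-1}$.
All its vertices have distance less than $\ell$ from $v$, so it avoids $W$.
Hence $(v,v_{\ell-1})$ is flat, and it is good by Lemma~\ref{lem:bramble}.

If $Q(v)$ continues after $v_\ell$, then $v_\ell\in D_0\setminus\{s_0\}$.
Let $y$ be its parent.
The rest of the path lies in $D(s_0,y)\subseteq D_0$.
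So $(s_0,y)$ is flat and $\dist(s_0,y)<\dist(s_0,z_0)$.
By the choice of $(s_0,z_0)$, the pair $(s_0,y)$ is good.
\end{proof}

\subsection{Choosing the Seed}

The following lemma is the usual construction of path separators, carried out for our forest.

\begin{lemma}\label{lem:pathsep}
There is a set $Y\subseteq V(F)$ such that $A\cup Y$ is a balanced separator of $G$, and $Y$ is covered by at most $2g+3$ paths $Q(v)$ and at most $(2g+3)(2\alpha+1)$ further vertices.
\end{lemma}

\begin{proof}
We first transfer the forest to an embedded graph $J$.
Delete from $\widehat G$ the hubs of the small vortices and all vertices of $G_0$ outside $V(F)\cup W_0$.
Add a new vertex $r$.
We define a spanning tree $T$ with root $r$ by specifying parents.
\begin{itemize}
\item The parent of the hub of a large vortex is $r$.
\item The parent of a society vertex of a large vortex is its hub.
\item For every other vertex $v\in V(G_0)\cap V(F)$, the parent is the next vertex of $G_0$ on $Q(v)$, or $r$ if there is none.
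\end{itemize}
In the last case, the segment of $Q(v)$ up to the next vertex of $G_0$ is an edge of $G_0$ or lies in a small vortex.
So its ends are adjacent in $\widehat G$.

Suppose that there is no next vertex.
If $Q(v)$ ended in $W_0$, its last vertex would have a neighbor in $F$ outside $W_0$ and would therefore be a society vertex.
So $Q(v)$ ends in $s_0$.
Either $v=s_0$, or $s_0$ is an inner vertex of a small vortex whose society contains $v$.
Hence $r$ has at most $\alpha+3$ children.
Let $J$ be the graph obtained by adding the edges from $r$ to its children.
Its Euler genus is at most $\alpha+2(\alpha+3)=g$.

Apply Lemma~\ref{lem:cotree} to $J$ and $T$, and denote the bags by $\beta(t)$.
For a society vertex $w$ of a large vortex, let $P(w)$ be the corresponding bag of the vortex.
Define
\[\beta'(t)\coloneqq V(F)\cap\Bigl(\beta(t)\cup\bigcup_{w\in\beta(t)\cap W_0}\partial P(w)\Bigr).\]
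On a path of $T$ ending in $r$, there is at most one vertex of $W_0$, and the vertices belonging to $F$ lie on a single path $Q(v)$.
So every set $\beta'(t)$ can be covered as required.

For every piece $P$ we now attach a new leaf with bag $P\cap V(F)$.
If $P=P(w)$, it is attached to a node $t$ with $w\in\beta(t)$.
If $P$ comes from a small vortex, it is attached to a node whose bag $\beta(t)$ contains the clique $\partial P\cap V(J)$.

\begin{claim}
The sets $\beta'(t)$ and the new bags form a tree decomposition of $F$.
\end{claim}

\begin{proof}
Every vertex and every edge of $F$ belongs to $J$ or lies in a piece, so it is contained in a bag.
We check that the nodes containing a given vertex $v$ form a subtree.

An inner vertex of a small vortex occurs in just one leaf.
A vertex of $G_0$ outside $W_0$ occurs in the same old nodes as before, and in some leaves attached to them.

Finally, let $v$ belong to a large vortex, and let $P_i,\dots,P_{i'}$ be the bags of the vortex that contain it.
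If $i=i'$ and $v\ne w_i$, then $v$ occurs in just one leaf.
Otherwise $v\in\partial P_j$ exactly for $i\le j\le i'$.
Then $v\in\beta'(t)$ if and only if $\beta(t)$ meets $\{w_i,\dots,w_{i'}\}$.
This set is connected in $J$, so these nodes form a subtree.
Every new leaf containing $v$ is attached to one of them.
\end{proof}

Some bag $Y$ of this decomposition is a balanced separator of $F$.
Then $A\cup Y$ is a balanced separator of $G$, since the components of $G-A$ other than $F$ have at most $n/2$ vertices.
The bag $Y$ cannot be contained in a piece $P$.
Indeed, $H(A\cup\partial P)$ is nonempty because $G$ is robust, and it avoids $A\cup P$ by Lemma~\ref{lem:light}.
So $Y=\beta'(t)$ for some $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:separator}]
It remains to prove \ref{item:balanced} for robust $G$.
By Lemmas~\ref{lem:paths} and~\ref{lem:pathsep}, the set $Y$ is covered by the intervals of at most $2(2g+3)$ good pairs and at most $(2g+3)(2\alpha+2)$ single vertices.
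Let $\bar p$ contain the single vertices and both members of each pair.
This requires at most $(2g+3)(2\alpha+6)\le k$ entries.

Let $X$ be the union of the classes of $\CS(G,(A,\bar p))$, and suppose that $H(X)\neq\emptyset$.
Since $A\subseteq X$, we have $H(X)\subseteq V(F)$.
Consider one of the good pairs $(s,z)$.
By Lemma~\ref{lem:thin}, the set $X$ contains a shield for each $U_j(s,z)$.
So $H(X)$ avoids all these sets, and hence it avoids the neighborhood of $C(s,z)$ in $F$.
On the other hand,
\[|H(X)|+|C(s,z)|>n/2+|F|/2\ge|F|,\]
so $H(X)$ meets $C(s,z)$.
Being connected, $H(X)$ is contained in $C(s,z)$, and therefore it avoids $D(s,z)$.

Thus $H(X)$ is a connected set of more than $n/2$ vertices that avoids $A\cup Y$.
This contradicts Lemma~\ref{lem:pathsep}.
\end{proof}

\section{Isomorphism for Graphs Excluding a Minor}\label{sec:algorithm}

Let $G$ and $G'$ be vertex-colored graphs with $n$ vertices that exclude $K_h$ as a minor.
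The separators from Theorem~\ref{thm:separator} may be large, so we cannot enumerate the bijections between them.
Instead, each recursive call returns the coset of all bijections between the separators chosen so far that extend to the current subproblem.

\subsection{Subproblems}

A \emph{part} of $G$ is a pair $(K,\CB)$, where $K\subseteq V(G)$ and $\CB$ is a $k$-sequence whose union $B$ satisfies $N(K)\subseteq B\subseteq V(G)\setminus K$.
Let $(K',\CB')$ be a part of $G'$ such that $\CB$ and $\CB'$ are compatible.
An \emph{isomorphism} between the two parts is a bijection $K\cup B\to K'\cup B'$ that
\begin{itemize}
\item restricts to an element of $\Bij(\CB,\CB')$,
\item preserves the colors of the vertices in $K$, and
\item preserves adjacency and non-adjacency for all pairs with at least one vertex in $K$.
\end{itemize}
We write $\Iso(K,\CB;K',\CB')$ for the set of restrictions of these isomorphisms to $B$.
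It is a coset, and it is empty if $|K|\ne|K'|$.
For $K=V(G)$, $K'=V(G')$ and empty sequences, it is nonempty if and only if $G\cong G'$.

\subsection{Combining Components}

We first show how to assemble the results for many components.
The components play the role of the hyperedges in \cite{Neuen20}: each imposes a condition on the classes it touches, and they may be permuted among each other.
The excluded minor ensures that either few classes or few components are involved.

\begin{lemma}\label{lem:combine}
Let $(K,\CB)$ and $(K',\CB')$ be parts with compatible sequences.
Let $K_1,\dots,K_r$ and $K_1',\dots,K'_{r'}$ be the components of $G[K]$ and $G'[K']$.
Given all cosets $\Lambda_{ij}\coloneqq\Iso(K_i,\CB;K_j',\CB')$, one can compute $\Iso(K,\CB;K',\CB')$ in $\NC$.
\end{lemma}

\begin{proof}
A bijection $\varphi\in\Bij(\CB,\CB')$ belongs to the desired coset if and only if the bipartite graph
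\[E_\varphi\coloneqq\{(i,j)\mid\varphi\in\Lambda_{ij}\}\]
has a perfect matching.
If $(i,j)$, $(i',j)$ and $(i',j')$ are edges of $E_\varphi$, then so is $(i,j')$, as one sees by composing the first isomorphism, the inverse of the second, and the third.
Hence every component of $E_\varphi$ is complete bipartite.
For a given $\varphi$, a perfect matching can therefore be found in $\NC$ by counting.

The \emph{type} of a component is the set of indices of the classes in which it has a neighbor.
We have $\Lambda_{ij}=\emptyset$ unless $K_i$ and $K_j'$ have the same type.
For each type $\tau$ that occurs, let $K_\tau$ and $K_\tau'$ be the unions of the components of this type, and put $\Lambda_\tau\coloneqq\Iso(K_\tau,\CB;K_\tau',\CB')$.
The desired coset is $\bigcap_\tau\Lambda_\tau$.
By Lemma~\ref{lem:cosets}, it suffices to compute each $\Lambda_\tau$.
We may assume that both graphs have the same number of components of type $\tau$, since otherwise $\Lambda_\tau=\emptyset$.

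\medskip\noindent\emph{Case $|\tau|\ge h$.}
For every component of type $\tau$, select one neighbor in each of the first $h$ classes of $\tau$.
If $h$ components selected the same vertices, then $G$ would contain $K_{h,h}$, and hence $K_h$, as a minor.
So there are at most $(h-1)k^h$ components of type $\tau$.
We enumerate the boundedly many bijections $\pi$ between the components of type $\tau$, and compute
\[\Lambda_\tau=\bigcup_\pi\bigcap_i\Lambda_{i\pi(i)}\]
by Lemma~\ref{lem:cosets}.

\medskip\noindent\emph{Case $|\tau|<h$.}
For components of type $\tau$, membership of $\varphi$ in $\Lambda_{ij}$ only depends on the restriction of $\varphi$ to the classes in $\tau$.
There are at most $(k!)^h$ possible restrictions.
We extend each of them arbitrarily to some $\varphi$, and test whether $E_\varphi$ has a perfect matching on the components of type $\tau$.
The coset $\Lambda_\tau$ consists of all bijections whose restriction passes the test.
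A representation is obtained from this list and the symmetric groups on the other classes.
\end{proof}

\subsection{The Recursive Algorithm}

Let $(K,\CB)$ and $(K',\CB')$ be parts with compatible sequences and $|K|=|K'|\ge1$.
We compute $\Iso(K,\CB;K',\CB')$ as follows.
Vertex colors are ignored when computing $\CS$.

\begin{enumerate}
\item\label{step:seed}
Find the first seed $\sigma$ of $G[K]$ for which the union $X$ of the classes of $\CS(G[K],\sigma)$ is a balanced separator of $G[K]$.
Let $\CC$ be the concatenation of $\CB$ and $\CS(G[K],\sigma)$.

\item\label{step:branch}
In parallel for every seed $\sigma'$ of $G'[K']$, define $X'$ and $\CC'$ in the same way from $\CS(G'[K'],\sigma')$.
Discard $\sigma'$ if $\CC$ and $\CC'$ are not compatible.
Otherwise proceed as follows.
\begin{enumerate}
\item\label{step:recurse}
Recursively compute $\Iso(K_i,\CC;K_j',\CC')$ for all components $K_i$ of $G[K\setminus X]$ and $K'_j$ of $G'[K'\setminus X']$ with $|K_i|=|K_j'|$.
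\item\label{step:combine}
Compute $\Iso(K\setminus X,\CC;K'\setminus X',\CC')$ by Lemma~\ref{lem:combine}.
\item\label{step:local}
Intersect this with the coset of all bijections in $\Bij(\CC,\CC')$ that preserve the colors on $X$, as well as adjacency and non-adjacency between $X$ and $X\cup B$.
Call the result $\Lambda(\sigma')$.
\end{enumerate}

\item\label{step:union}
Restrict all cosets $\Lambda(\sigma')$ to $B$ and return their union.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first check correctness.
The graph $G[K]$ excludes $K_h$ as a minor, so the seed in Step~\ref{step:seed} exists by Theorem~\ref{thm:separator}\ref{item:balanced}.
The pairs $(K_i,\CC)$ and $(K_j',\CC')$ are parts.
By induction, $\Lambda(\sigma')$ is the set of restrictions to $B\cup X$ of those isomorphisms from $(K,\CB)$ to $(K',\CB')$ that map $\CC$ to $\CC'$ class by class.
So every returned bijection lies in $\Iso(K,\CB;K',\CB')$.

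Conversely, an isomorphism $\varphi$ between the parts restricts to an isomorphism from $G[K]$ to $G'[K']$.
By Theorem~\ref{thm:separator}\ref{item:invariant}, it maps $\CC$ to the sequence $\CC'$ obtained from $\sigma'=\sigma^\varphi$.
So its restriction to $B$ is returned.
In particular, the union in Step~\ref{step:union} is a coset, and Lemma~\ref{lem:cosets} applies.

Next, we bound the resources.
The coset used in Step~\ref{step:local} is an intersection of conditions that each involve at most two classes, and each such condition can be evaluated by brute force.
Together with Theorem~\ref{thm:separator} and Lemmas~\ref{lem:cosets} and~\ref{lem:combine}, this shows that the work of a single call, apart from its recursive calls, is in $\NC$.
It has depth $\CO((\log n)^{c_0})$ for an absolute constant $c_0$, since $h$ only affects the polynomial size of the data.
Every returned coset is represented by $\CO(n\log n)$ generators.

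Each call makes $n^{\CO(1)}$ recursive calls, all in parallel, and $|K_i|\le|K|/2$ in each of them.
So the recursion has at most $\log n+1$ levels and $n^{\CO(\log n)}$ calls.
A call is identified by the seeds and components chosen on the way to it, which takes $\CO((\log n)^2)$ bits.
This gives uniform circuits of depth $\CO((\log n)^{c_0+1})$ and size $n^{\CO(\log n)}$.

To find an isomorphism, we make a second pass from the top.
Suppose a call is given an element $\psi$ of its output coset.
By Lemma~\ref{lem:cosets}, we can find a seed $\sigma'$ and an element $\varphi\in\Lambda(\sigma')$ that extends $\psi$.
We match the components using the graph $E_\varphi$ from the proof of Lemma~\ref{lem:combine}, and pass $\varphi$ to the calls for the matched pairs.
Every vertex receives its image at the call in which it belongs to $X$.
This pass obeys the same bounds.

Finally, the circuits can be evaluated depth-first in space polynomial in their depth and in $\log n$ \cite{Borodin77}.
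This proves the second assertion.
\end{proof}

\section{Conclusion}

We have shown that isomorphism on every proper minor-closed class can be decided in polylogarithmic space, and in polylogarithmic parallel time with quasipolynomially many processors.
The proof rests on balanced separators that are invariant once boundedly many vertices are fixed, and that split into color classes of bounded size.

The superpolynomial size of our circuits has a single source: a subproblem depends on the seeds chosen at all $\CO(\log n)$ earlier levels.
Can the separators be chosen so that every subproblem is described by a bounded number of vertices?
This would be a natural route to an $\NC$ algorithm.
It is also open whether logarithmic space suffices, as it does for bounded genus and bounded tree-width.
Finally, can the group computations be avoided, so that the Weisfeiler--Leman algorithm of bounded dimension identifies all $K_h$-minor-free graphs within polylogarithmically many rounds?

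\end{document}
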